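\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\head}{head}
\DeclareMathOperator{\tail}{tail}

\begin{document}
\title{A Liouville Theorem and the Full $0$-$1$-law\\ for Random Walk in I.I.D.\ Random Environment\\ in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every elliptic i.i.d.\ environment on $\Z^2$, almost surely, all harmonic functions that are $o(|x|^\alpha)$ are constant. The exponent $\alpha>0$ is universal. In particular, the quenched walk obeys a $0$-$1$-law for all shift-invariant events at once. Two walks in the same environment meet, and can be coupled, at a polynomial rate. If the law of the environment is symmetric, the walk closes loops around every finite set, and all nonnegative harmonic functions are constant. For environments that are only stationary, the space of bounded harmonic functions has dimension at most two.
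\end{abstract}

\section{Random walk in random environment}

Let $S$ be the set of probability vectors on $\{\pm e_1,\pm e_2\}$ with strictly positive entries. An \emph{environment} is a family $\omega=(\omega_x)_{x\in\Z^2}\in S^{\Z^2}$, so that all our environments are elliptic. It is \emph{uniformly elliptic} if its entries are bounded away from $0$. Under the \emph{quenched} law $P_x^\omega$, the walk $(X_n)_{n\ge0}$ is the Markov chain that starts at $x$ and jumps from $z$ to $z+e$ with probability $\omega_z(e)$.

For a probability measure $\mu$ on $S$, let $\P=\mu^{\otimes\Z^2}$ be the law of the \emph{i.i.d.\ environment}, and $\P_x=\E P_x^\omega$ the \emph{annealed} law. We call $\mu$ \emph{symmetric} if it is invariant under the map that turns $p(\cdot)$ into $p(-\,\cdot)$.

A function $h:\Z^2\to\R$ is \emph{harmonic} if $h(x)=\sum_e\omega_x(e)h(x+e)$ for all $x$. An event in path space is \emph{invariant} if deleting the first point of the path does not affect its occurrence. For $D\subseteq\R^2$, set
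\[
\tau_D:=\inf\{n\ge0:X_n\notin D\},\qquad T_D:=\inf\{n\ge0:X_n\in D\}.
\]
For bounded $D$, let $\nu_x^D$ be the law of $X_{\tau_D}$ under $P_x^\omega$. We write $\|\nu-\nu'\|=\sup_A|\nu(A)-\nu'(A)|$, and $B_R$ for the closed Euclidean disc of radius $R$ around $0$.

Kalikow \cite{Kal81} asked whether the event $\{X_n\cdot v\to\infty\}$ must have probability $0$ or $1$ in an i.i.d.\ environment. Zerner and Merkl \cite{ZM01} proved this in the plane; see also \cite{Zer07}. The case $d\ge3$ was settled recently in \cite{OAI26a}, and for uniformly elliptic environments with finite range of dependence in \cite{OAI26b}. Mixing cannot replace independence. Uniformly elliptic mixing counterexamples are due to Bramson, Zeitouni and Zerner \cite{BZZ06} for $d\ge3$, and to Heil \cite{Hei12} for $d=2$.

These results concern one particular event. The general question behind them is whether the walk can make \emph{any} lasting random choice, that is, whether there are nonconstant bounded harmonic functions. Liouville theorems are available when the walk has additional structure, such as a stationary law for the environment seen from the particle \cite{BDKY15}, or zero local drift \cite{BCDG18}. For a general i.i.d.\ law, neither such a stationary law nor an invariance principle is known. We are not aware of any earlier Liouville theorem or regularity estimate that covers all such laws.

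Our main theorem gives both in the plane. It needs no uniform ellipticity, no moment condition, and no assumption on the drift or the strength of the disorder.

\begin{thm}\label{main}
There is a universal $\alpha>0$ with the following property. For every $\mu$ there is $C<\infty$ such that, for all $R\ge r\ge1$ and all sites $x,y\in B_r$, each of the following is at most $C\,r\,R^{-\alpha}$:
\begin{enumerate}
\item[(a)] $\E\|\nu_x^{B_R}-\nu_y^{B_R}\|$;
\item[(b)] the annealed probability that two walks from $x$ and $y$, independent given $\omega$ and stopped on leaving $B_R$, have no site in common;
\item[(c)] if $\mu$ is symmetric, the annealed probability that the walk from $x$ leaves $B_R$ without having traced a loop around $B_r$.
\end{enumerate}
\end{thm}

Here a \emph{loop around} a set $A$ is a closed path that avoids $A$ and meets every infinite self-avoiding path starting in $A$.

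\begin{thm}\label{zeroone}
For every $\mu$, the following hold for $\P$-almost every $\omega$.
\begin{enumerate}
\item[(a)] Every harmonic function with $h(x)=o(|x|^\alpha)$ is constant.
\item[(b)] For every invariant event $A$, the probability $P_x^\omega(A)$ is $0$ or $1$ and does not depend on $x$. If $\omega$ is uniformly elliptic, the whole tail $\sigma$-field is trivial under $P_0^\omega$.
\item[(c)] Two independent walks $X,Y$ in $\omega$ almost surely satisfy $X_m=Y_n$ for arbitrarily large $m$ and $n$.
\item[(d)] If $\mu$ is symmetric, every nonnegative harmonic function is constant.
\end{enumerate}
\end{thm}

The exceptional set of environments does not depend on $A$. So $A$ may depend on $\omega$, and need not be invariant under spatial translations. For instance, every subset of $\Z^2$ is visited infinitely often with quenched probability $0$ or $1$. Taking $A=\{X_n\cdot v\to\infty\}$ and using the ergodicity of $\P$, one recovers the theorem of Zerner and Merkl.

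A homogeneous walk with drift shows that $\alpha\le1/2$ in Theorem \ref{main}. It also shows that Theorem \ref{main}(c) and Theorem \ref{zeroone}(d) do not hold for all $\mu$.

Our last theorem determines how far the $0$-$1$-law can fail without independence.

\begin{thm}\label{two}
In any stationary random environment on $\Z^2$, the space of bounded harmonic functions almost surely has dimension at most two.
\end{thm}

Heil's example is therefore extremal: its two directions of escape generate all invariant events, up to null sets.

Our arguments are planar, and we do not obtain the Liouville property for $d\ge3$. Nor do we decide whether the walk is recurrent for every symmetric $\mu$; Theorem \ref{main}(c) gives only that it keeps surrounding the origin.

\medskip\noindent\emph{Outline of the proofs, and organisation of the article.}
In Section \ref{roads}, we assume that the walk looks two-dimensional when measured against some ellipse, called a frame. We show that it can then be steered along prescribed roads at a universal cost. In Section \ref{frames}, steering at one scale produces a frame at the next. Section \ref{walk} uses crossing roads to prove Theorems \ref{main} and \ref{zeroone}. Theorem \ref{two} is proved separately in Section \ref{stat}.

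\medskip
Several ideas are borrowed. That two walks are independent until they first touch, and that a quenched probability should be examined at the contact point, goes back to \cite{ZM01,Zer07} and is also used in \cite{OAI26a}. The overall scheme follows Russo--Seymour--Welsh theory \cite{Rus78,SW78}, which was applied to symmetric walks in dynamic environments in \cite{BHKT23}. Lemma \ref{graft} takes the place of the positive association used in that theory, and the frames take the place of symmetry. The equation by which we choose the frames is that of Tyler's estimator \cite{Tyl87}. Section \ref{stat} combines Wilson's algorithm \cite{Wil96,BLPS01}, the entropy method \cite{KV83} and a fact about planar forests due to Garcia-Sanchez \cite{GS26}.

\section{Construction of roads}\label{roads}

\subsection{Notation}

\subsubsection{Paths and frozen environments}

All paths are nearest-neighbour paths, and we also view them as polygonal curves. Two such curves that meet have a site in common. We write $X[0,n]$ for the path up to time $n$, and also for its set of sites.

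A law $Q$ on environments is \emph{frozen on} $H\subseteq\R^2$ if the vectors $\omega_x$, $x\in H$, are deterministic, and the others are i.i.d.\ with law $\mu$. Its annealed law is written $Q_x$. The case $H=\emptyset$ gives $\P$. Suppose we condition on the environment in a bounded set $H$, and on one or two walks up to their exits from $H$. Then the environment is frozen on $H$.

The letter $c$ denotes a positive constant that may change from line to line. It is \emph{universal} unless stated otherwise. In particular, it depends neither on $\mu$ nor on the frozen part of the environment.

\subsubsection{Frames}

Fix
\[
\eta:=10^{-4},\qquad\delta:=10^{-12},\qquad\varepsilon:=10^{-16}.
\]
A filled ellipse $F$ centred at $0$ is the unit disc of a scalar product on $\R^2$. Once $F$ is fixed, lengths $|\cdot|$, determinants, rectangles and norms of linear functionals refer to that scalar product. We write $F(z,s):=z+sF$.

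\begin{dfn}
$F$ is a \emph{frame} if $|e_1|,|e_2|\le\varepsilon$ and, for every linear functional $f$ of norm one,
\begin{equation}\label{bal}
\P_0\big(|f(X_n)|\ge\tfrac12\text{ for some }n\le\tau_{2F}\big)\ge\tfrac13.
\end{equation}
\end{dfn}

For the rest of this section, a frame $F$ is fixed. Put $\mathfrak a:=|\det(e_1,e_2)|$, and $\area(J):=\mathfrak a\cdot\#J$ for $J\subseteq\Z^2$. Lattice cells have diameter at most $2\varepsilon$, so
\begin{equation}\label{rect}
\area(J)\le(s+4\varepsilon)(t+4\varepsilon)\quad\text{if $J$ lies in a rectangle with sides $s$ and $t$.}
\end{equation}

\begin{lem}\label{cross}
Let $\gamma,\gamma'$ be finite paths with displacements $u,v$. The set of $y\in\Z^2$ for which $y+\gamma'$ meets $\gamma$ has area at least $|\det(u,v)|$.
\end{lem}

\begin{proof}
We may assume that $u$ and $v$ are linearly independent. For any $y\in\Z^2$, the bi-infinite paths $\gamma+\Z u$ and $y+\gamma'+\Z v$ follow two transversal lines within bounded distance, so they meet. Hence the set in question contains a point of each coset of $\Z u+\Z v$. There are $|\det(u,v)|/\mathfrak a$ cosets.
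\end{proof}

\subsection{Grafting one walk onto another}

The quenched probability of following a finite path depends only on the sites from which the path departs. For frozen $Q$, this gives the \emph{first contact principle}. Let $w$ and $\gamma$ be finite paths, where $\gamma$ avoids $w$ except possibly at its last point. Then the annealed probability that two walks begin with $w$ and $\gamma$ is the same in a common environment as in two independent environments.

The next lemma says that if a walk is likely to hit an independent walk on its way to a target, then it is likely to hit that target itself.

\begin{lem}\label{graft}
Let $Q$ be frozen, $D$ bounded and $x,y\in D$. For sets of sites $\Gamma\subseteq D$, put $\varphi(\Gamma):=Q_x(T_\Gamma<\tau_D)$. Let $W$ have law $Q_y$, and let $T$ be a stopping time of $W$ with $W_T\in\Gamma$ on $\{T<\tau_D\}$. Then
\[
\E\big[\varphi(W[0,T]);\,T<\tau_D\big]\le2\sqrt{\varphi(\Gamma)}.
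\]
\end{lem}

\begin{proof}
The left side is the probability that $T<\tau_D$ and that an independent walk $X$ of law $Q_x$ hits $W[0,T]$ before leaving $D$. Decompose this event according to $W[0,T]$ and to $X$ up to the first hit. By the first contact principle, we may let both walks run in a common environment $\omega$.

Put
\[
h(z):=P_z^\omega(T_\Gamma<\tau_D),\qquad M:=\max_{n<\tau_D}h(X_n).
\]
On our event, $W$ enters the set $X[0,\tau_D-1]$ and visits $\Gamma$ then or later, all before leaving $D$. Given $\omega$ and $X$, this has probability at most $M$, by the strong Markov property. The left side is thus at most $\E M$.

The strong Markov property for $X$ gives $P_x^\omega(M\ge s)\le h(x)/s$. Hence $\E M\le s+\varphi(\Gamma)/s$ for all $s>0$. Optimize over $s$.
\end{proof}

\subsection{Pieces and junctions}

Condition \eqref{bal} still allows a walk that runs along a straight line with a random direction. We first rule this out. A path from $0$ is \emph{bent} if it contains sites $a,b$ with $|\det(a,b)|\ge\delta$.

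\begin{lem}\label{bent}
$\P_0\big(X[0,\tau_{10F}]\text{ is bent}\big)\ge c$.
\end{lem}

\begin{proof}
The path $X[0,\tau_{2F}]$ lies in $3F$. Covering by discs of radius $\delta$, we find a universal $c_1>0$ and a point $u$ with $2\le|u|\le3$ such that this path visits $F(u,\delta)$ with probability at least $c_1$. Apply \eqref{bal} to a functional vanishing at $u$. After decreasing $c_1$, we find in the same way a point $v$ with $\frac12\le|v|\le3$ and $|\det(u,v)|\ge1$ such that $F(v,\delta)$ is visited with probability at least $c_1$.

We are done if $X[0,\tau_{2F}]$ is bent with probability at least $c_1/2$, so assume it is not. Then, with probability at least $c_1/2$, the walk reaches $F(u,\delta)$ without leaving
\[
S_u:=\{a\in3F:|\det(a,u)|\le4\delta\}.
\]
The same holds with $v$ in place of $u$.

Take two paths $\gamma,\gamma'$ of these two kinds, stopped at their targets. By Lemma \ref{cross}, the sites $y$ for which $y+\gamma'$ meets $\gamma$ have area at least $\frac12$. They lie in $6F$. By \eqref{rect}, an area of at least $\frac14$ remains if we also require
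\begin{equation}\label{generic}
|\det(y,v)|>\eta,\qquad|\det(y+v,u)|>\eta.
\end{equation}
Averaging over $y\in6F$, we find a deterministic site $y$ satisfying \eqref{generic} with the following property. With probability at least $c$, two independent annealed walks produce such paths, and $y+\gamma'$ meets $\gamma$. By Lemma \ref{graft}, with probability at least $c$ the walk from $0$ reaches a site $b\in F(y+v,\delta)$ without leaving $D:=S_u\cup(y+S_v)\subseteq9F$.

We check that it is then bent. By \eqref{generic}, $|\det(b,u)|\ge\eta/2$, so $b\notin S_u$. Let $a$ be the last site of $S_u$ visited before $b$. It has a neighbour in $y+S_v$, so $|\det(a,v)|\ge\eta/2$. The identity
\[
\det(a,b)\det(u,v)=\det(a,u)\det(b,v)-\det(a,v)\det(b,u)
\]
gives $9|\det(a,b)|\ge\eta^2/4-108\,\delta\ge9\delta$.
\end{proof}

\begin{dfn}
A \emph{piece} is a path $w=X[0,\tau_{100F}]$ sampled under $\P_0$. Its \emph{head} is $\head(w):=X[0,\tau_{10F}]$.

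Let $\gamma$ be a finite path with a site at distance at least $1$ from its endpoint. Its \emph{tail}, $\tail(\gamma)$, is its final part, beginning at the last such site.
\end{dfn}

The tail of a piece comes after its head. By Lemma \ref{bent}, we can fix a functional $\theta$ of norm one such that, with probability at least $c$, a piece has a bent head and ends in $\{\theta\ge70\}$. We call such pieces \emph{good}.

For a path $\gamma$ with a tail and a piece $w$ with a bent head, define the set of \emph{junctions}
\[
J(\gamma,w):=\{y\in\Z^2:\ y+\head(w)\text{ meets }\tail(\gamma)\}.
\]
It lies within distance $13$ of the endpoint of $\gamma$, and
\begin{equation}\label{junction}
\area J(\gamma,w)\ge\delta/22.
\end{equation}
To see \eqref{junction}, let $u$ be the displacement of $\tail(\gamma)$, and let $a,b\in11F$ witness that $\head(w)$ is bent. We have $|u|\ge1$ and $\det(a,b)\,u=\det(u,b)\,a+\det(a,u)\,b$. So one of $|\det(u,a)|$, $|\det(u,b)|$ is at least $\delta/22$, and Lemma \ref{cross} applies.

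We shall steer by choosing junctions with a bias. Let $w,w'$ be independent pieces conditioned to be good, let $J=J(w,w')$, and let $\bar y$ be the barycentre of $J$. Put $m:=\E\bar y$. Then $|m|\ge\theta(m)\ge57$. Choose a functional $f$ of norm one with $f(m)=0$, and define two probability measures on $J$ by
\[
U^\pm_{w,w'}(y):=\frac1{\#J}\Big(1\pm\frac{f(y-\bar y)}{26}\Big).
\]
Their averaged means $m^\pm:=\E\sum_yy\,U^\pm_{w,w'}(y)$ are deterministic vectors.

\begin{lem}\label{basis}
$|m^\pm|\le114$ and $|\det(m^+,m^-)|\ge2\varepsilon^2$.
\end{lem}

\begin{proof}
The first bound holds since $J\subseteq114F$. By \eqref{rect}, the sites of $J$ with $|f(y-\bar y)|\le\varepsilon$ have area at most $162\,\varepsilon\le\delta/44$. By \eqref{junction}, the variance of $f$ on $J$ is therefore at least $\varepsilon^2/2$. Hence $m^\pm=m\pm m'$ with $f(m')\ge\varepsilon^2/52$. Finally, $|\det(m^+,m^-)|=2|m|f(m')$.
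\end{proof}

\subsection{Steering the walk}

\begin{dfn}
A \emph{route} is a sequence $z_0,\dots,z_k\in\R^2$, $k\ge1$, whose increments belong to $\{m^+,m^-\}$ and change at most three times. If $\mu$ is symmetric, the increments $-m^+$ and $-m^-$ are allowed too. The \emph{road} of the route is $\bigcup_iF(z_i,2000\sqrt k)$, and its \emph{end} is the last of these discs.
\end{dfn}

\begin{prop}\label{steer}
For all $k\ge1$ and $q>0$ there is a universal $p(k,q)>0$ with the following property. Let $Q$ be frozen on $H$, let $D$ be bounded, and let $z_0,\dots,z_k$ be a route whose road lies in $D\setminus H$. If $|x-z_0|\ge2$ and $Q_x(T_{F(z_0,1)}<\tau_D)\ge q$, then
\[
Q_x(\text{the walk reaches the end of the road before leaving }D)\ge p(k,q).
\]
\end{prop}

\begin{proof}
\emph{Step 1: a chain of independent pieces.} Assume first that $z_i-z_{i-1}=m^{s_i}$ with $s_i\in\{+,-\}$. Let $\gamma$ be the walk of law $Q_x$, conditioned to hit $F(z_0,1)$ before leaving $D$, and stopped there. Independently, let $w_1,\dots,w_{k+1}$ be independent pieces conditioned to be good. Given these paths, choose independently
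\begin{itemize}
\item $y_1$ uniformly in $J(\gamma,w_1)$, and
\item $y_{i+1}-y_i$ with law $U^{s_i}_{w_i,w_{i+1}}$, for $1\le i\le k$.
\end{itemize}
The increments $y_{i+1}-y_i$ have length at most $114$ and mean $z_i-z_{i-1}$. Those with even index are independent, and so are those with odd index. By Kolmogorov's inequality, with probability at least $\frac12$ all the centred partial sums have length at most $1000\sqrt k$. Since $|y_1-z_0|\le14$, we then have
\begin{equation}\label{inside}
F(y_{i+1},101)\subseteq F(z_i,2000\sqrt k)\qquad\text{for }0\le i\le k.
\end{equation}

If $\mu$ is symmetric, a reflected piece is again a piece. For increments $-m^\pm$, we use reflected good pieces and the reflected measures $U^\pm$. Where a reflected and an unreflected piece follow each other, we choose the junction uniformly. This happens at most three times and moves the means by at most $3\cdot228$ in total. So \eqref{inside} again holds with probability at least $\frac12$.

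We now make the starting points deterministic. Given the paths, a sequence $(y_i)$ can only be chosen if
\begin{equation}\label{links}
y_1\in J(\gamma,w_1),\qquad y_{i+1}-y_i\in J(w_i,w_{i+1})\quad(1\le i\le k).
\end{equation}
By \eqref{junction}, it is then chosen with probability at most $(44\,\mathfrak a/\delta)^{k+1}$. By \eqref{rect}, at most $(229^2/\mathfrak a)^{k+1}$ sequences can occur at all. The factors $\mathfrak a$ cancel. Hence there is a deterministic sequence $(y_i)$ satisfying \eqref{inside} for which \eqref{links} has probability at least $c^{k+1}$. We fix it. Removing the conditioning on the paths costs at most a further factor $q\,c^{k+1}$.

\emph{Step 2: grafting.} Now let $w_1,\dots,w_{k+1}$ be independent unconditioned pieces. Put $\Gamma_i:=y_i+\head(w_i)$, and let $\Gamma_{k+2}$ be the set of sites in the end of the road. Let $L_i$ be the event that $y_i+\tail(w_i)$ meets $\Gamma_{i+1}$. By \eqref{inside}, $L_{k+1}$ always holds. With $\varphi$ as in Lemma \ref{graft}, define
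\[
a_i:=\E\big[\varphi(\Gamma_i);\,L_i\cap\dots\cap L_{k+1}\big],\qquad a_{k+2}:=\varphi(\Gamma_{k+2}).
\]
Step 1 shows that $a_1\ge q\,c^{k+1}$.

By \eqref{inside}, the path $y_i+w_i$ stays in $D\setminus H$, so it is the beginning of a walk of law $Q_{y_i}$. Condition on $w_{i+1},\dots,w_{k+1}$. Let $T$ be the first time after the end of its head at which this walk visits $\Gamma_{i+1}$. On $L_i$ we have $T<\tau_D$, and the path up to time $T$ contains $\Gamma_i$. Lemma \ref{graft} gives
\[
\E\big[\varphi(\Gamma_i);\,L_i\,\big|\,w_{i+1},\dots,w_{k+1}\big]\le2\sqrt{\varphi(\Gamma_{i+1})}.
\]
By Jensen's inequality, $a_i\le2\sqrt{a_{i+1}}$. Thus $a_{k+2}\ge4(a_1/4)^{2^{k+1}}$.
\end{proof}

\begin{rmk}\label{cover}
A road that avoids $0$ can be lifted, disc by disc, to the universal cover of $\R^2\setminus\{0\}$. Give the sites of the lift independent vectors of law $\mu$, and take the lifted road as $D$. Proposition \ref{steer} holds there with the same proof. Indeed, Lemma \ref{graft} uses only the independence of the sites and the Markov property. Moreover, by \eqref{inside}, consecutive pieces lie in consecutive discs, and the lifts of these are glued along their whole intersection.
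\end{rmk}

\section{Properties of frames}\label{frames}

\subsection{Heuristics}

For simple random walk, large discs are frames. For a walk with drift, a frame is an ellipse of length $R$ and width about $\sqrt R$, aligned with the drift. In general we do not know the right shape, and we find it by a fixed point argument. If an ellipse is too thin, the walk leaves it through its long sides. The exit distribution therefore pushes very thin ellipses towards rounder ones, and somewhere there must be an equilibrium. Steering gives a universal meaning to ``too thin'', relative to the previous frame.

\subsection{Strips are left quickly}

\begin{lem}\label{strip}
Let $F$ be a frame or the Euclidean unit disc, and let $b\ge1$. There is $R$ such that, for every functional $g$ of norm one,
\[
\P_0\big(|g(X_n)|>2b\text{ for some }n<\tau_{RF}\big)\ge\tfrac9{10}.
\]
For a frame, $R$ depends only on $b$. For the Euclidean disc, it depends on $b$ and $\mu$.
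\end{lem}

\begin{proof}
In this proof, constants may depend on $b$, and in the Euclidean case on $\mu$. We find $K$ and $c$ such that, for all $r\ge0$, all $Q$ frozen on $rF$ and all $x\in(r+1)F$,
\begin{equation}\label{trial}
Q_x\big(|g(X_n)|>2b\text{ for some }n<\tau_{(r+2K)F}\big)\ge c.
\end{equation}
Conditioning successively at the exits from $rF$, for $r=0,2K,4K,\dots$, then proves the lemma.

Take $K\ge4b+3$. On leaving $(r+K)F$, the walk either satisfies $|g|>2b$ or is in
\[
V:=\{z:|g(z)|\le2b,\ r+K\le|z|\le r+K+1\}.
\]
We may assume that it is in $V$ with probability at least $\frac12$. The set $V$ has two components, with diameters bounded in terms of $b$.

Suppose $F$ is a frame. Then there is $z_0\in V$ such that $F(z_0,1)$ is hit by that time with probability at least some $q=q(b)>0$. By Lemma \ref{basis}, one of $|g(m^+)|$, $|g(m^-)|$ is at least $\varepsilon^2/114$. Take the straight route from $z_0$ with that increment, and with $k$ so large that $k\varepsilon^2/114-2000\sqrt k>4b$. The end of its road lies in $\{|g|>2b\}$. For $K$ large enough, the road lies in $(r+2K)F\setminus rF$. Proposition \ref{steer} gives \eqref{trial}.

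Suppose $F$ is the Euclidean disc. From any site of $V$, taking $n:=\lceil6b\rceil$ steps in a suitable coordinate direction leads to $\{|g|>2b\}$. Take $K\ge n+2$, and choose $\kappa>0$ with $\mu(\min_ep(e)\ge\kappa)>0$. With probability at least $c$, all transition probabilities within distance $n$ of $V$ are at least $\kappa$. In that case, a walk that arrives in $V$ takes those steps with probability at least $\kappa^n$. This gives \eqref{trial} again.
\end{proof}

\subsection{There are frames at all scales}

\begin{lem}\label{brouwer}
With $F$, $b$ and $R$ as in Lemma \ref{strip}, there is an ellipse $F'$ that satisfies \eqref{bal} in its own scalar product, and for which $bF\subseteq F'\subseteq10RF$.
\end{lem}

\begin{proof}
We use the scalar product of $F$. Put $s:=\sqrt{10Rb}$ and $\rho:=\frac12\log(10R/b)$. Let $\mathcal D$ be the set of symmetric operators $Z$ on $\R^2$ with trace zero and eigenvalues in $[-\rho,\rho]$. This is a closed two-dimensional disc. For $Z\in\mathcal D$, the ellipse $F_Z:=se^ZF$ lies between $bF$ and $10RF$.

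Let $t$ be uniform on $[1,2]$ and independent of the walk, which has law $\P_0$. Let $\xi$ be the unit vector in the direction of $e^{-Z}X_{\tau_{tF_Z}}$, and put
\[
\Phi(Z):=\E[\xi\xi^{\mathsf T}]-\tfrac12\mathrm{Id}.
\]
This operator is symmetric and has trace zero. For all but finitely many $t$, the set $tF_Z\cap\Z^2$ is unchanged by small perturbations of $Z$. So $\Phi$ is continuous, by dominated convergence.

Let $Z\in\partial\mathcal D$. Then $F_Z$ has semi-axes $10R$ and $b$. Let $v$ be a unit vector along the major axis. By Lemma \ref{strip}, with probability at least $\frac9{10}$ the walk leaves $tF_Z$ at a site of $RF$, and then $|\xi\cdot v|\le\frac1{10}$. Hence $\E(\xi\cdot v)^2\le0.11$, and
\[
\operatorname{tr}\big(Z\Phi(Z)\big)=\rho\,\big(2\,\E(\xi\cdot v)^2-1\big)<0.
\]
The vector field $\Phi$ thus points inwards on $\partial\mathcal D$. By Brouwer's theorem it has a zero $Z$. Put $F':=F_Z$.

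For every unit vector $u$ we now have $\E(\xi\cdot u)^2=\frac12$, so $|\xi\cdot u|\ge\frac12$ with probability at least $\frac13$. The map $s^{-1}e^{-Z}$ carries $F'$ to $F$, the exit site lies outside $F'$, and $\tau_{tF'}\le\tau_{2F'}$. This proves \eqref{bal} for $F'$.
\end{proof}

\begin{cor}\label{scales}
For every $L\ge2$ there is $\Lambda$, depending only on $L$, with the following property. For every $\mu$ there are frames $F_0,F_1,\dots$ with $B_1\subseteq F_0$ and
\[
LF_j\subseteq F_{j+1}\subseteq\Lambda F_j\qquad\text{for all }j\ge0.
\]
\end{cor}

\begin{proof}
Apply Lemma \ref{brouwer} to the Euclidean disc with $b=1/\varepsilon$ to obtain $F_0$. Apply it to $F_j$ with $b=L$ to obtain $F_{j+1}$. All these ellipses contain $B_{1/\varepsilon}$, so they are frames.
\end{proof}

\section{Properties of the random walk}\label{walk}

Given a frame $F$, we use $m^+,m^-$ as a basis of $\R^2$, and call them \emph{east} and \emph{north}. Let $K(s)$ be the square $[-s,s]^2$ in these coordinates. By Lemma \ref{basis}, $K(1)$ and $F$ are comparable up to universal factors. So we can fix a universal integer $N\ge100$ and a universal $L\ge2$ such that
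\[
2000\sqrt{20N}\,F\subseteq K(N/10),\qquad K(10N)\subseteq LF.
\]
The road of a route with at most $20N$ steps then stays within $N/10$ of the route, in both coordinates.

\subsection{Two walks meet}

\begin{prop}\label{meet}
Let $F$ be a frame, let $Q$ be frozen on $F$, and let $x,y\in2F$. With annealed probability at least $c$, two walks from $x$ and $y$ in a common environment visit a common site before leaving $LF$. Moreover, the $Q$-expectation of $\|\nu_x^{LF}-\nu_y^{LF}\|$ is at most $1-c$.
\end{prop}

\begin{proof}
The walk from $x$ has to cross $\partial K(N)$. So there is $z_0\in\partial K(N)$ such that, with probability at least $c$, it hits $F(z_0,1)$ before leaving $K(2N)$.

If $z_0$ is on the top or bottom side of $K(N)$, take the route that goes
\begin{itemize}
\item east, until the first coordinate is at least $3N$,
\item then north, until the second coordinate is at least $6N$,
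\item then east, until the first coordinate is at least $9N$.
\end{itemize}
Otherwise, omit the first leg. The route has at most $20N$ steps, and its road avoids $K(N/2)\supseteq F$.

Apply Proposition \ref{steer}, with $D\subseteq K(10N)$ the union of $K(2N)$ and the road. A path in $D$ from $x$ to the end of the road crosses the square $[4N,8N]^2$ from west to east. So the walk from $x$ makes such a crossing before leaving $LF$, with probability at least $c$. Exchanging the coordinates, the walk from $y$ crosses the same square from south to north with probability at least $c$.

In independent environments, the two walks therefore meet with probability at least $c$. By the first contact principle, the same is true in a common environment.

For the second claim, fix $\omega$ and put $\Theta:=1-\|\nu_x^{LF}-\nu_y^{LF}\|$. Choose a set $A$ of exit sites such that $h(z):=\nu_z^{LF}(A)$ satisfies $1-h(x)+h(y)=\Theta$. If the walks meet, then the first one visits $\{h\le\frac12\}$ or the second one visits $\{h\ge\frac12\}$. By the maximal inequality for nonnegative martingales, this has quenched probability at most $2(1-h(x))+2h(y)=2\Theta$. So $\Theta$ has mean at least $c$.
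\end{proof}

\subsection{Loops}

\begin{lem}\label{oneloop}
Let $\mu$ be symmetric and $F$ a frame. There is a site $x$ such that, with $\P_x$-probability at least $c$, the walk traces a loop around $F$ before leaving $LF\setminus F$.
\end{lem}

\begin{proof}
Take a site $x$ within $F$-distance $1$ of the point $(N,-2N)$. There is $z_0$ with $|z_0-x|=3$ such that the walk hits $F(z_0,1)$ before leaving $F(x,4)$, with probability at least $c$. From $z_0$, take the route with $3N$ steps north, $2N$ west, $2N$ south and $3N$ east. Its road lies in $K(3N)\setminus K(N/2)$. It goes once around the origin, and its last leg crosses its first leg near $(N,-N)$.

Lift the road as in Remark \ref{cover}, so that these two legs lie on different sheets. With probability at least $c$, the walk on the lift reaches the end without leaving the lifted road. Its projection then crosses the square $(N,-N)+K(N/2)$ from south to north on the first leg, and from west to east on the last. So the walk visits two different lifts of some site.

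Stop it the first time this happens. The sites from which it has departed so far have distinct projections. The stopped path therefore has the same annealed probability as its projection has under $\P_x$. The projection contains a closed subpath that avoids $K(N/2)$ and has nonzero winding number about $0$. This is a loop around $F$. Summing over the stopped paths finishes the proof.
\end{proof}

\begin{prop}\label{loops}
Let $\mu$ be symmetric and $F$ a frame. There are a universal $\beta>0$ and an event $G$ with $\P(G)\ge2\beta$, depending only on the environment in $LF\setminus F$, such that the following holds on $G$. Given $\omega$ and its path up to time $\tau_F$, a walk started in $F$ traces a loop around $F$ between the times $\tau_F$ and $\tau_{LF}$ with probability at least $\beta^2$.
\end{prop}

\begin{proof}
Let $4\beta$ be the constant of Lemma \ref{oneloop}. Let $g(z)$ be the quenched probability that the walk from $z$ traces a loop around $F$ before leaving $LF\setminus F$. Let $G$ be the event that $LF\setminus F$ contains a loop around $F$ on which $g\ge\beta^2$.

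Consider the walk of Lemma \ref{oneloop} until it leaves $LF\setminus F$. By the strong Markov property, each of the following has probability at most $\beta$:
\begin{itemize}
\item it traces a loop around $F$ that begins at a site with $g<\beta$;
\item it visits $\{g<\beta^2\}$ and later visits $\{g\ge\beta\}$.
\end{itemize}
With probability at least $2\beta$, it traces a loop and neither of these happens. That loop begins, and hence ends, in $\{g\ge\beta\}$. So it lies in $\{g\ge\beta^2\}$, and $\P(G)\ge2\beta$.

On $G$, a walk from $F$ must hit such a loop between the times $\tau_F$ and $\tau_{LF}$. Apply the strong Markov property at the first hit.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Take the frames of Corollary \ref{scales} for the universal $L$ fixed above. Then $\Lambda$ is universal too. By enlarging $C$, we may assume $F_0\subseteq B_R$. Let $j_1$ be the least index with $B_r\subseteq F_{j_1}$, and $j_2$ the greatest with $F_{j_2}\subseteq B_R$.

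For $j\ge j_1$, put $d_j:=\|\nu_x^{F_j}-\nu_y^{F_j}\|$. Write $\nu_x^{F_j}-\nu_y^{F_j}=d_j(\pi-\pi')$, where $\pi,\pi'$ are probability measures on $2F_j$. These objects depend only on the environment in $F_j$. Since $LF_j\subseteq F_{j+1}$, the strong Markov property gives
\[
d_{j+1}\le d_j\sum_{x',y'}\pi(x')\pi'(y')\,\big\|\nu_{x'}^{LF_j}-\nu_{y'}^{LF_j}\big\|.
\]
Condition on the environment in $F_j$ and use Proposition \ref{meet}. This yields $\E d_{j+1}\le(1-c)\,\E d_j$.

For (b) and (c), condition in addition on the walks up to their exits from $F_j$. By Propositions \ref{meet} and \ref{loops}, a meeting, respectively a loop around $F_j$, occurs before the exit from $F_{j+1}$ with conditional probability at least $c$.

Each of the three quantities is thus at most $(1-c)^{j_2-j_1}$, for a universal $c\le\frac12$. We have $(1-c)^{-j_1}\le L^{j_1}\le Lr$. Also $\Lambda^{j_2}\ge R/C'$, where $C'$ depends only on $F_0$. The theorem follows with $\alpha:=-\log(1-c)/\log\Lambda$.
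\end{proof}

\subsection{Consequences}

\begin{proof}[Proof of Theorem \ref{zeroone}]
(a) By Theorem \ref{main}(a) and Fatou's lemma, almost surely
\[
\liminf_{R\to\infty}R^\alpha\|\nu_x^{B_R}-\nu_y^{B_R}\|<\infty\qquad\text{for all }x,y.
\]
If $h$ is harmonic, then $|h(x)-h(y)|\le2\max_{B_{R+1}}|h|\cdot\|\nu_x^{B_R}-\nu_y^{B_R}\|$. For $h=o(|x|^\alpha)$, the right side tends to $0$ along a subsequence.

(b) The function $h(x)=P_x^\omega(A)$ is bounded and harmonic, hence constant. Since $h(X_n)\to\mathbf 1_A$ almost surely, the constant is $0$ or $1$.

Now let $\omega$ be uniformly elliptic, with transition operator $\Pi$, and let $A$ be a tail event. There are functions $u_n:\Z^2\to[0,1]$ with $u_n=\Pi u_{n+1}$ and $P_0^\omega(A\mid X_0,\dots,X_n)=u_n(X_n)$. The chain $\Pi^2$ stays put with probability bounded below. Comparing binomial distributions, we get $\|\Pi^{2k+2}-\Pi^{2k}\|_{\infty\to\infty}\to0$, and so $u_n=u_{n+2}$. The function equal to $u_0$ on even sites and to $u_1$ on odd sites is therefore harmonic, hence constant. So $A$ is trivial.

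(c) By Theorem \ref{main}(b), almost surely two walks from any pair of sites meet with probability one. Apply the Markov property at an arbitrary fixed time.

(d) Let $h\ge0$ be harmonic and $y\in B_r$. By the maximum principle, there is an infinite self-avoiding path from $y$ on which $h\ge h(y)$. By Theorem \ref{main}(c), the walk from $0$ almost surely traces a loop around $B_r$, and so hits this path. Optional stopping for the nonnegative martingale $h(X_n)$ gives $h(0)\ge h(y)$. Thus $h$ attains its maximum at $0$, and is constant.
\end{proof}

\section{Stationary environments}\label{stat}

Theorem \ref{two} needs two lemmata. By an \emph{oriented forest} we mean a map $a:\Z^2\to\Z^2$ that sends each site to a neighbour and has no periodic points. Its trees are the components of the graph with edges $\{x,a(x)\}$. They are all infinite. A site is \emph{old} if it lies on the forward orbits of infinitely many sites.

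The first lemma is a form of the fact that a stationary planar forest has at most two one-ended trees \cite{GS26}. We include a proof for our setting.

\begin{lem}\label{forest}
A stationary oriented forest almost surely has at most two trees or has an old site.
\end{lem}

\begin{proof}
Consider the dual edges that separate sites of different trees. They form a stationary graph with no vertex of degree one. It has no cycle, since all trees are infinite. Hence the number of its vertices of degree at least three in a box is bounded by the number of its edges leaving the box. As in \cite{BK89}, stationarity shows that there are no such vertices. The graph is thus a disjoint union of bi-infinite paths. Along each of them, the sites on a given side belong to a single tree.

If there are at least three trees, some tree $\mathcal T$ borders two of these paths. Join the two by a finite self-avoiding path $\pi$ in $\mathcal T$, prolonged by two half-edges. This cuts the region between them into two parts, each containing infinitely many sites of $\mathcal T$. All forward orbits in $\mathcal T$ merge, so they end up in one part. The orbit of every site of $\mathcal T$ in the other part passes through $\pi$. Hence some site of $\pi$ is old.
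\end{proof}

Define
\[
I(x):=\sum_e\omega_x(e)\,\sup_h|h(x+e)-h(x)|^2,
\]
where $h$ ranges over the harmonic functions with values in $[0,1]$. By compactness, the supremum is the decreasing limit of $\|\nu_{x+e}^{B_R}-\nu_x^{B_R}\|^2$. In particular it is measurable in $\omega$.

\begin{lem}\label{entropy}
If the walk in $\omega$ is transient, then
\[
E_0^\omega\sum_{n\ge0}I(X_n)\mathbf 1_{X_n\in B_R}\le\log\#(B_{R+1}\cap\Z^2).
\]
\end{lem}

\begin{proof}
Let $\ell$ be the last site of $B_{R+1}$ that the walk visits. For $x\in B_{R+1}$, let $\lambda_x$ be its law under $P_x^\omega$. Given $\ell$, the law of the path after that visit does not depend on $x$. A harmonic $h$ with values in $[0,1]$ satisfies $h(x)=E_x^\omega\lim_nh(X_n)$. Hence $|h(x+e)-h(x)|\le\|\lambda_{x+e}-\lambda_x\|$ for $x\in B_R$.

The entropy of the conditional law of $\ell$ given $X_0,\dots,X_n$ is a nonnegative supermartingale. It starts at no more than $\log\#(B_{R+1}\cap\Z^2)$. When $X_n=x\in B_R$, its expected decrease is $\sum_e\omega_x(e)\,\mathrm{KL}(\lambda_{x+e}\,|\,\lambda_x)$. This is at least $I(x)$, by Pinsker's inequality. Now sum over $n$.
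\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
For a recurrent chain, bounded harmonic functions are constant. Transience is a translation invariant property of $\omega$, so we may condition on it.

Given $\omega$, run Wilson's algorithm rooted at infinity \cite{Wil96,BLPS01}. That is, enumerate the sites, and from each in turn run a walk until it hits the paths already drawn, or forever. Then draw its loop-erasure. This produces an oriented forest $a$. Its law does not depend on the enumeration: this is Wilson's theorem for the chain stopped outside a finite set, and transience allows passage to the limit. Consequently $(\omega,a)$ is stationary. Moreover, the forward orbit of any site is distributed as the loop-erasure of the walk from that site.

Put $I_k(x):=E_x^\omega I(X_k)$. An old site has preimages under every power of $a$. By stationarity,
\[
\E\,I_k(a^i(0))=\E\big[I_k(0)\,\#\{x:a^i(x)=0\}\big]\ge\E\big[I_k(0);\,0\text{ is old}\big].
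\]
The sites $a^i(0)$, $0\le i<R$, are distinct sites of $B_R$ visited by the walk from $0$. The Markov property and Lemma \ref{entropy} therefore give
\[
R\;\E\big[I_k(0);\,0\text{ is old}\big]\le\E\,E_0^\omega\sum_nI(X_{n+k})\mathbf 1_{X_n\in B_R}\le\log\#(B_{R+k+1}\cap\Z^2).
\]
Let $R\to\infty$. Almost surely, all $I_k$ vanish at all old sites. By ellipticity, if there is an old site then $I\equiv0$, and all bounded harmonic functions are constant.

Suppose now that the bounded harmonic functions of $\omega$ form a space of dimension at least three. Then there are disjoint invariant events $A_1,A_2,A_3$ of positive probability. The functions $h_i(x):=P_x^\omega(A_i)$ have sum at most $1$, and $h_i(X_n)\to\mathbf 1_{A_i}$. So for any $\sigma>0$ there are sites $x_i$ with $h_i(x_i)>1-\sigma$.

With probability at least $1-3\sigma$, each $h_i$ tends to $1$ along the forward orbit of $x_i$. These three orbits then lie in different trees. As $\sigma$ is arbitrary, the forest almost surely has at least three trees, given such an $\omega$. By Lemma \ref{forest} and the previous step, these environments form a null set.
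\end{proof}

\end{document}
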